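\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\no}[1]{{:}\,#1\,{:}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
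\newtheorem{rem}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lem}[defn]{Lemma}

\title{Semiclassical expansion of the Heisenberg antiferromagnet:
the case of infinite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spin-wave theory, founded by Anderson and Kubo in 1952, describes the
ground state of the Heisenberg antiferromagnet by a formal series in
the inverse of the spin $S$. Following the strategy used by Deleporte
for the wells of a Toeplitz operator, we prove that on $\Z^d$, for
every $d\geq 2$, all the terms of this series are finite and that the
series is asymptotic as $S\to+\infty$. The thermodynamic limit is taken
first, and there is no external field or anisotropy. The result covers
the energy, the staggered magnetization and all local correlations.
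\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Motivations}

A classical antiferromagnet on $\Z^d$ has least energy when
neighbouring spins point in opposite directions. Quantum spins cannot
do so, because their components do not commute, and a zero-point motion
remains. This motion should be small when the spin $S$ is large.
Anderson \cite{And52} and Kubo \cite{Kubo} treated it as a family of
harmonic oscillators, the spin waves, and Oguchi \cite{Oguchi} computed
the first anharmonic correction. Higher orders have been evaluated
since \cite{HZA}, and the resulting series in $1/S$ is one of the
standard tools of magnetism \cite{Manousakis}. Its best known
prediction is that, on the square lattice, the ordered moment is
reduced from $S$ to about $S-0.197$.

Rigorous results are much weaker. Anderson's bounds \cite{And51}, or
Lieb's classical limit \cite{Lieb}, give the energy per site as
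$-dS^2+O(S)$. Reflection positivity proves N\'eel order
\cite{DLS,NP,KLS} and symmetry breaking \cite{KT}, and gives lower
bounds on the ordered moment. For the \emph{ferromagnet}, whose ground
states are explicit, the harmonic approximation to the free energy is
justified in \cite{CS,CG,CGS}, and an upper bound at the next order is
proved in \cite{Ben}. Expansions to all orders in presence of a broken
continuous symmetry are known for \emph{classical} spins at low
temperature. They are due to Bricmont, Fontaine, Lebowitz, Lieb and
Spencer \cite{BFLLS} for the rotator and to Giuliani and Ott \cite{GO}
for the $O(N)$ models in dimension at least three; see also
\cite{Balaban}. For the quantum antiferromagnet, as far as we know,
even Anderson's constant $0.197$ had not been justified.

A fixed finite number of spins is well understood. The spin $S$ is the
K\"ahler quantization of the sphere at level $2S$, and spin Hamiltonians
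are Toeplitz operators. When the symbol has non-degenerate wells,
Deleporte \cite{Del} proved, in the spirit of Helffer and Sj\"ostrand
\cite{HS}, that low-energy states concentrate at the scale $S^{-1/2}$
and are governed by a quadratic model on the Bargmann space. If a
single well is selected, the lowest eigenvalue has a complete expansion
in $1/S$. Some degenerate minima are treated in \cite{Del2}. In these
works the constants depend on the number of spins, and the expansion
rests on a spectral gap.

The antiferromagnet has infinitely many degrees of freedom, and its
quadratic model is gapless. We show that the method of wells can
nevertheless be carried out, and that it justifies spin-wave theory at
every order.

\subsection{Quantum spins in infinite volume}

Fix $d\geq 2$ and let $S\in\frac12\mathbb N$. Each site $x$ carries spin
operators $\bS_x=(S^1_x,S^2_x,S^3_x)$ on $\mathbb C^{2S+1}$. Let
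$\eps_x=(-1)^{x_1+\dots+x_d}$, and let $\bN_x=\eps_x\bS_x$ be the
staggered spin. On the torus $\T_\ell=(\Z/2\ell\Z)^d$, $\ell\geq2$,
consider
\[
H_{\ell,h}=\sum_{\langle xy\rangle}\bS_x\cdot\bS_y-h\sum_xN^3_x ,
\]
where $\langle xy\rangle$ runs over unordered pairs of neighbours. Let
$\omega_{\ell,h}$ be the normalized trace on the lowest eigenspace. This
state inherits every symmetry of $H_{\ell,h}$. In particular it is
invariant under rotations about the third axis, and neither
$\omega_{\ell,h}(N^3_x)$ nor $\omega_{\ell,h}(\bS_x\cdot\bS_y)$ depends
on the site or on the bond.

\begin{defn}
A \emph{limit state} is a weak limit of states $\omega_{\ell_i,h_i}$
with $\ell_i\to\infty$ and $h_i\to0$. It is a \emph{N\'eel state} if it
is obtained by letting first $\ell\to\infty$ and then $h\downarrow0$,
along subsequences.
\end{defn}

The choice $h_i=0$ is allowed; it gives the limits of the
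rotation-invariant ground states. The function
$e(S,h)=\lim_\ell|\T_\ell|^{-1}\min\Sp(H_{\ell,h})$ is concave in $h$.
The \emph{energy per site} and the \emph{staggered magnetization} are
\[
e(S)=e(S,0),\qquad m(S)=-\partial_he(S,0^+).
\]
Every limit state satisfies $\omega(\bS_x\cdot\bS_y)=e(S)/d$ on each
bond. By concavity, every N\'eel state satisfies $\omega(N^3_x)=m(S)$.

\subsection{Main results}

Let $\gamma_k=\frac1d\sum_i\cos k_i$ and, integrating over
$[-\pi,\pi]^d$, let
\[
\alpha=1-\int\sqrt{1-\gamma_k^2}\,\frac{\dd k}{(2\pi)^d},\qquad
\beta=\frac12\int\Big(\frac1{\sqrt{1-\gamma_k^2}}-1\Big)
\frac{\dd k}{(2\pi)^d}.
\]
For $d=2$ one has $\alpha\approx0.158$ and $\beta\approx0.197$.

\begin{theorem}\label{thm:A}
Let $d\geq2$. There are real sequences $(e_n)_{n\geq1}$ and
$(m_n)_{n\geq2}$ such that, for every $J\geq1$, as $S\to+\infty$,
\begin{align*}
e(S)&=-d\Big(S+\frac\alpha2\Big)^2+\sum_{n=1}^Je_nS^{-n}+O(S^{-J-1}),\\
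m(S)&=S-\beta+\sum_{n=2}^Jm_nS^{-n}+O(S^{-J-1}).
\end{align*}
Moreover, uniformly over limit states $\omega$, with $R$ running over
the powers of $2$,
\[
\lim_{R\to\infty}\omega\Big(\Big|R^{-d}\sum_{x\in[0,R)^d}\bN_x\Big|^2\Big)
=m(S)^2+O(S^{-\infty}).
\]
\end{theorem}

The last statement means that the inequality of Koma and Tasaki
\cite{KT} between long-range order and spontaneous magnetization is an
equality to all orders in $1/S$.

\begin{theorem}\label{thm:B}
Let $d\geq2$ and let $\cO$ be a non-commutative polynomial of degree $r$
in the $S^a_x$, with coefficients independent of $S$. There is a
sequence $(c_n(\cO))_{n\geq0}$ such that, for every $J$, uniformly over
N\'eel states $\omega$,
\[
\omega(\cO)=\sum_{n=0}^Jc_n(\cO)S^{r-n}+O(S^{r-J-1}).
\]
If the polynomial $\cO$ is invariant under rotations, the same holds
uniformly over all limit states.

The coefficients are those of spin-wave theory: at each order, the sum
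of the connected Dyson--Maleev graphs for $\cO$, computed with the
infrared cut-off of Subsection \ref{ss:prop}, converges to $c_n(\cO)$
when the cut-off is removed.
\end{theorem}

Nothing is claimed about convergence of the series, about a fixed small
value of $S$, or about the chain $d=1$.

\subsection{Methods -- a well without a spectral gap}

We take from \cite{Del} a plan in three steps. First, positivity and the
eigenvalue equation give concentration at the scale $S^{-1/2}$, with
all moments, before any expansion is attempted. Second, on concentrated
vectors the operator equals a flat quadratic model plus polynomial
corrections, up to $O(S^{-\infty})$. Third, one solves order by order by
inverting a model operator, and the moments control the remainders.

In the first step, positivity of the symbol gives errors proportional
to the volume. We replace it with the Gaussian domination of Dyson, Lieb
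and Simon \cite{DLS}, combined with exponential weights in the manner of
Agmon \cite{Agmon}. In the second step we use the variables of Dyson and
Maleev \cite{Dyson,Maleev}, whose good behaviour at long wavelength is
known in physics \cite{HKHH}.

The third step is where the gap is missed. As in \cite{BFLLS,GO}, we
combine a priori moment bounds with integration by parts. If one keeps
the wavelengths below $L$, a direct estimate of the $n$-th remainder
gives $(L^2/S)^n$. This forces $L\ll\sqrt S$, and the discarded
wavelengths then limit the accuracy to a fixed power of $S$. We
therefore treat the wavelengths in slices of ratio about $S^{1/4}$. In
each slice the direct estimate suffices and leaves an error
$O(S^{-\infty})$. Between slices we only need bounds on the
\emph{formal} effective interaction, which we obtain from Polchinski's
equation \cite{Pol}, with smoothed norms similar to those of Duch
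\cite{Duch}. Any given accuracy is reached after a number of slices
independent of $S$, so that no cluster expansion or large-field analysis
is required. To split the true field into slices we add an auxiliary
Gaussian noise, a device familiar from block-spin transformations and
from the probabilistic reading of Polchinski's flow \cite{BBD}.

\subsection{Outline}

Section \ref{s:loc} proves the concentration estimates. Section
\ref{s:model} introduces the quadratic model and derives an equation of
motion for the true correlation functions. Section \ref{s:formal} deals
only with formal series and shows that they are infrared finite. In
Section \ref{s:asym} we compare the two and prove the theorems. The
Appendix recalls the proof of Gaussian domination, with the field $h$
included.

Constants $C$ may depend on $d$ and on the degrees and orders under
consideration. They never depend on $S$, on the state, or on positions
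and times. We assume $S\geq8$, we set
\[
g=\frac1{2S},
\]
and $a\lesssim b$ means $a\leq C(\log S)^Cb$.

\section{Localization}\label{s:loc}

\subsection{A weighted estimate}

Let $\omega$ be a limit state. Write
$H=\sum_{\langle xy\rangle}\bS_x\cdot\bS_y$ for the formal sum on $\Z^d$.
Then $\omega(B^*[H,B])\geq0$ for each local operator $B$, so that
$\omega$ is a ground state. We work in its GNS representation, with
cyclic vector $\Omega$, and we use the following standard facts
(\cite{BR}, Proposition 5.3.19 and Theorem 6.2.4). There is a
self-adjoint operator $K\geq0$ with $K\Omega=0$. Local operators preserve
its domain and satisfy
\[
[K,B]=S^{-1}[H,B].
\]
The vectors $B\Omega$, with $B$ local, form a core. Finally, $e^{isK}$
belongs to the von Neumann algebra generated by the local operators,
hence commutes with the centre of this algebra.

Positivity enters through the next result.

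\begin{prop}[Gaussian domination \cite{DLS}]\label{prop:GD}
For all $\ell,h$, all $a\in\{1,2,3\}$ and all $\varphi:\T_\ell\to\R$,
\[
H_{\ell,h}-\sum_{\langle xy\rangle}(\varphi_x-\varphi_y)(N^a_x-N^a_y)
+\frac12\sum_{\langle xy\rangle}(\varphi_x-\varphi_y)^2
\geq\min\Sp(H_{\ell,h}).
\]
\end{prop}

For any family $(B_x)$ and any $R\in\{1,2,4,\dots\}$, let $\bar B_{x,R}$
be the average of $B_y$ over the cube $x+[0,R)^d$. We call \emph{weight}
any of the operators
\[
A=\pm S^{-1/2}R^{(d-1)/2}\big(\bar N^a_{x,R}-\bar N^a_{x,2R}\big).
\]

\begin{lem}\label{lem:weight}
There is $C_0$, depending only on $d$, such that for every weight $A$,
\begin{align}
\|e^A\phi\|&\leq C_0\|\phi\|&&\text{for all }\phi\in\ker K,\label{eq:w1}\\
\|e^Ae^{-tK}\phi\|&\leq\max\big(\|e^A\phi\|,C_0\|\phi\|\big)
&&\text{for all $\phi$ and all }t\geq0.\label{eq:w2}
\end{align}
\end{lem}

\begin{proof}
Write $A=S^{-1/2}\sum_yf_yN^a_y$. The function $f$ has zero sum, is
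supported in a cube of side $2R$, and satisfies $|f_y|\leq R^{-(d+1)/2}$.
Thus $\|f\|_2^2\leq C/R$. On a large torus, solve $-\Delta\varphi=f$. The
Poincar\'e inequality in the cube gives
$\|\nabla\varphi\|_2^2=\sum f_y\varphi_y\leq CR\|f\|_2\|\nabla\varphi\|_2$,
so $\|\nabla\varphi\|_2^2\leq CR$. Proposition \ref{prop:GD}, applied to
$\mu\sqrt S\varphi$ with $\mu\in\R$, yields for each local $B$
\[
S^{-1}\omega_{\ell,h}(B^*[H_{\ell,h},B])\geq
\omega_{\ell,h}\big(B^*(\mu A-CR\mu^2)B\big).
\]
In the limit, $K\geq\mu A-CR\mu^2$. Optimizing over $\mu$, we obtain for
every unit vector $\psi$ in the domain of $K$
\begin{equation}\label{eq:conf}
\langle\psi,K\psi\rangle\geq\frac{\langle\psi,A\psi\rangle^2}{CR}.
\end{equation}

Next, $A=\sum_y\theta_yS^a_y$ with $\theta_y=S^{-1/2}\eps_yf_y\in[-1,1]$.
Conjugation by $e^A$ multiplies the raising and lowering operators of
$S^a_y$ by $e^{\pm\theta_y}$. Hence the self-adjoint part of
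$e^AKe^{-A}-K$ is
\[
S^{-1}\sum_{\langle xy\rangle}\big(\cosh(\theta_x-\theta_y)-1\big)
\big(\bS_x\cdot\bS_y-S^a_xS^a_y\big),
\]
whose norm is at most $CS\sum\theta_y^2\leq C/R$.

Let $\phi\neq0$ be in the domain of $K$ and let
$\psi=e^A\phi/\|e^A\phi\|$. By Jensen's inequality,
$\|\phi\|^2/\|e^A\phi\|^2=\langle\psi,e^{-2A}\psi\rangle\geq
e^{-2\langle\psi,A\psi\rangle}$, that is,
$\langle\psi,A\psi\rangle\geq\log(\|e^A\phi\|/\|\phi\|)$. Together with
\eqref{eq:conf}, this shows that for $C_0$ large enough
\[
\|e^A\phi\|>C_0\|\phi\|\quad\Longrightarrow\quad
\re\langle e^A\phi,e^AK\phi\rangle>0 .
\]
This proves \eqref{eq:w1}. Since $\|e^{-tK}\phi\|\leq\|\phi\|$, it also
shows that $t\mapsto\|e^Ae^{-tK}\phi\|$ decreases wherever it exceeds
$C_0\|\phi\|$, which proves \eqref{eq:w2}.
\end{proof}

\subsection{The position of the well}

\begin{prop}\label{prop:M}
As $R\to\infty$, $\bar\bN_{x,R}$ converges strongly to a triple $\bM$ of
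central self-adjoint operators, independent of $x$, and
$\big\||\bM|-S\big\|\leq C\sqrt S$. In a N\'eel state, $\bM=m(S)\be_3$.
\end{prop}

\begin{proof}
By \eqref{eq:w1}, applied to $\pm A$, every $\phi\in\ker K$ satisfies
\[
\|(\bar N^a_{x,R}-\bar N^a_{x,2R})\phi\|\leq C\sqrt S\,R^{-(d-1)/2}\|\phi\|.
\]
Since $d\geq2$, this is summable over $R$, so $\bar N^a_{x,R}\Omega$
converges. The operators $\bar N^a_{x,R}$ are bounded by $S$. Their
commutators with any local operator tend to $0$ in norm, and so does
$\bar N^a_{x,R}-\bar N^a_{y,R}$. Hence they converge strongly to a central
operator $M^a$ which does not depend on $x$.

Let $P$ be a non-zero spectral projection of $\bM$. Then $P\Omega\neq0$,
because $\Omega$ is cyclic, and $\phi=P\Omega/\|P\Omega\|$ belongs to
$\ker K$. Therefore $\sum_a\|(N^a_x-M^a)\phi\|^2\leq CS$, whereas
$\sum_a\|N^a_x\phi\|^2=S(S+1)$. It follows that
$\big|\,\||\bM|\phi\|-S\,\big|\leq C\sqrt S$. As $P$ is arbitrary, the
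bound on $|\bM|-S$ follows.

For the last claim $S$ is fixed. Let $H_R$ be the part of $H$ inside
$[0,R)^d$. For every unit vector $\be\in\R^3$, by rotation invariance,
\[
R^{-d}H_R-h\,\be\cdot\bar\bN_{0,R}\geq e(S,h)-o(1)\qquad(R\to\infty).
\]
We have $R^{-d}\omega(H_R)\to e(S)$. Applying the inequality with $h=0$
to $P\Omega$ and to $(1-P)\Omega$, we see that
$R^{-d}\langle\phi,H_R\phi\rangle\to e(S)$ as well. For $h>0$ it then
gives $h\langle\phi,\be\cdot\bM\phi\rangle\leq e(S,0)-e(S,h)$. Letting
$h\downarrow0$ and varying $P$ and $\be$, we get $|\bM|\leq m(S)$. In a
N\'eel state $\langle\Omega,M^3\Omega\rangle=m(S)$, which forces
$\bM=m(S)\be_3$.
\end{proof}

We now move the well to the north pole. Choose a Borel map
$\mathcal R:\R^3\to SO(3)$ with $\mathcal R(w)w=|w|\be_3$, equal to the
identity on $\R_+\be_3$, and let
\[
\tilde\bS_x=\mathcal R(\bM)\bS_x,\qquad\tilde\bN_x=\eps_x\tilde\bS_x,
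\qquad\eta_x=S^{-1/2}(\tilde\bN_x-S\be_3).
\]
The entries of $\mathcal R(\bM)$ commute with $K$ and with all local
operators. Hence the $\tilde\bS_x$ are again spins $S$, commuting at
different sites, and rotation-invariant polynomials take the same value
on $\bS$ and on $\tilde\bS$. The rule $[K,B]=S^{-1}[H,B]$ remains true for
polynomials $B$ in the $\tilde\bS_x$. In a N\'eel state,
$\tilde\bS_x=\bS_x$.

\subsection{Concentration}

From now on $\Psi$ is an arbitrary unit vector of $\ker K$; all bounds
are uniform in $\Psi$. A \emph{word} of length $m$ in a family of
operators is a vector
\[
\Phi=e^{-t_0K}B_1e^{-t_1K}B_2\cdots e^{-t_{m-1}K}B_m\Psi ,
\]
where $t_i\geq0$ and the $B_i$ belong to the family.

\begin{prop}\label{prop:conc}
Every word $\Phi$ of length $m$ in the $\eta^a_y$ satisfies
$\|\Phi\|\lesssim1$, and $\|\bar\eta^a_{x,R}\Phi\|\lesssim R^{-1/2}$ for
$a=1,2$.
\end{prop}

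\begin{proof}
For each weight $A$ one has
$\|\eta^a_y\|+\|e^A\eta^a_ye^{-A}\|\leq C\sqrt S$, because
$|\theta_y|\leq1$. By Lemma \ref{lem:weight} and induction on $m$,
$\|e^{\pm A}\Phi\|\leq CS^{m/2}$. The inequality
$|s|\leq\lambda+e^{-\lambda}(e^s+e^{-s})$, with $\lambda=m\log S$, gives
\[
\|A\Phi\|\leq C\big(1+\|\Phi\|\log S\big).
\]
Summing over the scales $R,2R,4R,\dots$, we find
\[
S^{-1/2}\|(\bar N^a_{x,R}-M^a)\Phi\|\leq CR^{-1/2}\big(1+\|\Phi\|\log S\big).
\]
Now
$\sqrt S\,\bar\eta_{x,R}=\mathcal R(\bM)(\bar\bN_{x,R}-\bM)+(|\bM|-S)\be_3$.
For $R=1$, Proposition \ref{prop:M} yields
$\|\eta^a_x\Phi\|\leq C(1+\|\Phi\|\log S)$, and the first claim follows by
induction on $m$. The second one follows since the term $(|\bM|-S)\be_3$
has no component along $a=1,2$.
\end{proof}

\section{The quadratic model}\label{s:model}

\subsection{Flat coordinates}

Let $\nu_x=S-\tilde N^3_x$. From $|\tilde\bN_x|^2=S(S+1)$ we get
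$\nu_x=\frac12(|\eta_x|^2-1)$. In the standard basis
$|0\rangle,\dots,|2S\rangle$ of the spin $\tilde\bS_x$, labelled by the
eigenvalues of $\nu_x$, define for $0\leq n<2S$
\begin{align*}
a^+_x|n\rangle&=\sqrt{n+1}\,(1-gn)^{-\eps_x/2}|n+1\rangle,\\
a^-_x|n+1\rangle&=\sqrt{n+1}\,(1-gn)^{\eps_x/2}|n\rangle,
\end{align*}
and $a^+_x|2S\rangle=a_x^-|0\rangle=0$. These two operators are not
adjoint to each other. Their norms are at most $2S$. If $\Pi_x$ is the
projection on $\nu_x=2S$, then
\begin{equation}\label{eq:ccr}
a^+_xa^-_x=\nu_x,\qquad[a^-_x,a^+_x]=1-(2S+1)\Pi_x .
\end{equation}
Set $(p_x,q_x)=(a^-_x,a^+_x)$ if $\eps_x=1$, and
$(p_x,q_x)=(-a^+_x,-a^-_x)$ if $\eps_x=-1$. Colons denote the ordering
with every $a^+$ to the left of every $a^-$. The usual matrices of the
spin operators give, on both sublattices, the Dyson--Maleev formulas
\begin{equation}\label{eq:DM}
\tilde N^+_x=\sqrt{2S}\,p_x,\qquad
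\tilde N^-_x=\sqrt{2S}\,\no{q_x(1-gp_xq_x)},\qquad
\tilde N^3_x=S-\no{p_xq_x},
\end{equation}
where $\tilde N^\pm=\tilde N^1\pm i\tilde N^2$. For neighbours $x,y$ we
have $\bS_x\cdot\bS_y=-\tilde\bN_x\cdot\tilde\bN_y$, hence the exact
identity
\begin{equation}\label{eq:bond}
\bS_x\cdot\bS_y=-S^2+S\,\no{(p_x-p_y)(q_x-q_y)+g\,p_xp_y(q_x-q_y)^2}.
\end{equation}
Only differences of $q$ appear on the right. This is how the rotation
symmetry will be used.

\begin{lem}\label{lem:words}
Every word $\Phi$ of length $m$ in the $p_y,q_y$ satisfies, for each $J$,
\[
\|\Phi\|\lesssim1,\qquad\|\Pi_x\Phi\|\lesssim S^{-J},\qquad
\|\bar p_{x,R}\Phi\|\lesssim R^{-1/2}+S^{-J}.
\]
\end{lem}

\begin{proof}
By \eqref{eq:DM}, $\sqrt2\,p_y=\eta^1_y+i\eta^2_y$ and
$\sqrt2\,q_y(1-g\nu'_y)=\eta^1_y-i\eta^2_y$, where $\nu'_y$ is $\nu_y$ on
even sites and $\nu_y-1$ on odd sites. Thus, for any $J'$,
\[
q_y=\frac{\eta^1_y-i\eta^2_y}{\sqrt2}\sum_{n<J'}(g\nu'_y)^n
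+q_y(g\nu'_y)^{J'} .
\]
The first term is a polynomial in $\eta_y$ with bounded coefficients.
Substitute it for each factor $q_y$ of $\Phi$, one at a time, starting
from the right. In each error term, $(\nu'_y)^{J'}$ and everything to its
right form a combination of words in $\eta$, while the other factors
have norm at most $2S$. By Proposition \ref{prop:conc} the total error is
$\lesssim S^{m-J'}$. Taking $J'$ large, we deduce the first and third
bounds from the same proposition. The second follows from the first,
since $\Pi_x=\Pi_x(ga^+_xa^-_x)^J$.
\end{proof}

\subsection{The equation of motion}

We equip $\Z^d\times\R$ with the product of the counting and Lebesgue
measures. A point $X$ consists of a site, a time and, when appropriate,
a label $p$ or $q$. We consider commuting variables $u(X)$, also written
$p_x(t)$ or $q_x(t)$. A \emph{polynomial} is a finite sum
\[
F=\sum_m\int F_m(\dd X_1\cdots\dd X_m)\,u(X_1)\cdots u(X_m),
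\]
where the $F_m$ are symmetric finite measures, and $\|F\|$ is the sum of
their total variations. We say that $F$ is \emph{local} if it is a finite
combination of monomials, independent of $S$, and \emph{neutral} if each
of its monomials has as many $p$ as $q$.

We write $\delta F$ for the derivative with respect to $u$, and
$b\cdot\delta F=\int b(X)\,\delta F(\dd X)$. If $\cK$ is a bounded
symmetric kernel, $\cK\delta F(X)=\cK(X,\cdot)\cdot\delta F$, and
$\Delta_\cK F=\iint\cK\,\delta^2F$. If $\rho$ is a linear operator,
$F\circ\rho$ is the polynomial $u\mapsto F(\rho u)$.

\begin{defn}
Arrange the factors of a monomial so that their times satisfy
$t_1\geq\dots\geq t_m$, with the $a^+$ before the $a^-$ at equal times.
If $B_1,\dots,B_m$ are the corresponding operators, set
\[
\E[u(X_1)\cdots u(X_m)]=
\langle\Psi,B_1e^{-(t_1-t_2)K}B_2\cdots e^{-(t_{m-1}-t_m)K}B_m\Psi\rangle .
\]
We extend $\E$ to polynomials by integration.
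\end{defn}

The functional $\E$ is only linear; no positivity will be used. By Lemma
\ref{lem:words}, $|\E[F]|\lesssim\|F\|$.

Let $\sA$ be the adjacency operator of $\Z^d$ and let $\eps$ be
multiplication by $\eps_x$. Set $\sB=2d+\sA$ and
$\sB'=2d-\sA=\eps\sB\eps$. With $^\top$ denoting transposition, and
components in the order $(p,q)$, the \emph{model operator} is
\[
\cP=\begin{pmatrix}0&\sT^\top\\ \sT&0\end{pmatrix},\qquad
\sT=\eps\partial_t+\sB' .
\]
The interaction and its derivative are
\[
U=g\int\sum_{\langle xy\rangle}p_x(t)p_y(t)\big(q_x(t)-q_y(t)\big)^2\dd t,
\qquad V(X)=\frac{\delta U}{\delta u(X)} .
\]
Up to translation, $g^{-1}V(X)$ is one of finitely many local
polynomials.

\begin{prop}\label{prop:SD}
Let $F$ be a monomial of degree $m$ and let $f(X)=\E[u(X)F]$. In the
sense of distributions,
\[
\cP f+\E[VF]=\E[\delta F]+r ,
\]
where $r$ is the sum of a function which is uniformly $O(S^{-\infty})$
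and of at most $m$ point masses of size $O(S^{-\infty})$. Moreover $f$ is
left-continuous in time if $u(X)$ corresponds to $\pm a^-$, and
right-continuous otherwise.
\end{prop}

\begin{proof}
Let $B$ be the operator corresponding to $u(X)$. Away from the times
occurring in $F$, the function $f$ is $C^1$ in time, and its derivative
is obtained by replacing $B$ with $[K,B]$. At one of these times, its
jump is obtained by inserting the commutator of $B$ with the ordered
product of the factors of $F$ at that time. The one-sided continuity is
the ordering convention.

We compute these commutators by \eqref{eq:ccr}. Each term which contains
a projection $\Pi_x$ is $O(S^{-\infty})$, because the vector to the right
of $\Pi_x$ is a word and the factors to its left have norm at most $2S$.
Without these terms, $[p_x,q_x]=\eps_x$, and \eqref{eq:bond} gives
\[
\eps_x[K,p_x]=-(\sB'p)_x-\no{\frac{\delta U}{\delta q_x}},\qquad
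\eps_x[K,q_x]=(\sB'q)_x+\no{\frac{\delta U}{\delta p_x}} .
\]
Likewise, the jumps contribute $\E[\delta F/\delta q]$ to
$\eps\partial_t\E[pF]$, and $\E[\delta F/\delta p]$ to
$-\eps\partial_t\E[qF]$.
\end{proof}

\subsection{The propagator}\label{ss:prop}

Let $\Box=\sB\sB'-\partial_t^2$. This operator commutes with $\eps$. Its
symbol $\tau^2+4d^2(1-\gamma_k^2)$ vanishes only for $\tau=0$ and
$k\in\{0,(\pi,\dots,\pi)\}$, and its inverse is locally integrable since
$d\geq2$. As $\eps\sA=-\sA\eps$, the inverse of $\sT$ is
\[
G=(\sB-\eps\partial_t)\Box^{-1}.
\]
Its kernel is a continuous function plus the kernel of
$(\eps\partial_t+1)^{-1}$. We fix the values at equal times by taking the
latter to be
\begin{equation}\label{eq:jump}
\delta_{xy}\,e^{-|t-s|}\,1_{\{\eps_x(t-s)>0\}} .
\end{equation}

Fix a smooth radial function $\chi$ on $\R^{d+1}$, supported in the unit
ball and equal to $1$ on the ball of radius $\frac12$. For $L\geq1$, let
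$\chi_L$ be the Fourier multiplier $\chi(Lk,L\tau)$, $k\in[-\pi,\pi]^d$,
and let $\chi'_L=\eps\chi_L\eps$. The operator $\sB$ is invertible on the
support of $\chi_L$. Set
\[
\rho_L^\pm=(1\mp\eps\partial_t\sB^{-1})\chi_L,\qquad
\rho_L=\begin{pmatrix}\rho_L^+&0\\0&\rho_L^-\end{pmatrix},\qquad
c_L=\chi_L\sB\Box^{-1}\begin{pmatrix}0&1\\1&0\end{pmatrix},
\]
and, for $L\geq2$,
\[
\cC=\begin{pmatrix}0&G\\G^\top&0\end{pmatrix},\qquad
\cD_L=\rho_1c_L\rho_1^\top=\begin{pmatrix}0&G_L\\G_L^\top&0\end{pmatrix},
\qquad\Gamma_L=(1-\rho_L)\cD_L .
\]
Thus $\cC=\cP^{-1}$ is the spin-wave propagator, and $\cC-\cD_L$ is the
\emph{propagator with infrared cut-off}. We also set $\rho_0=1$,
$\cD_0=\cC$ and $\Gamma_0=0$. For a kernel, $\|\cK\|_1$ denotes
$\sup_X\int|\cK(X,Y)|\dd Y$.

\begin{lem}\label{lem:prop}
Let $L\geq2$.
\begin{enumerate}
\item The kernel of $\cC-\cD_L$ is bounded and rapidly decreasing away
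from the diagonal, and $(\cC-\cD_L)\cP=1-\rho_L$.
\item If $a=0$ or $2\leq a\leq L/2$, then $\rho_a\rho_L=\rho_L$,
$\rho_a\cD_L=\rho_L\cD_a=\cD_L$ and $\rho_a\Gamma_L=\Gamma_L$. The kernel
$\Gamma_L$ is symmetric.
\item For every $r$, the kernel of $\dot c_L:=-\partial_Lc_L$ is bounded
by $CL^{-d}(1+|X-Y|/L)^{-r}$. Moreover $\|\rho_L\|_1\leq C$ and
$\|\cD_L\|_\infty+\|\Gamma_L\|_\infty\leq CL^{1-d}$.
\item For $z\in\Z^d$,
$\int|\rho_L(X,Y+z)-\rho_L(X,Y)|\dd Y\leq C|z|/L$.
\end{enumerate}
\end{lem}

\begin{proof}
From $\sB'\eps=\eps\sB$ we get
$\sT\rho^+_L=\sT^\top\rho^-_L=\Box\sB^{-1}\chi_L$, and the same for
$L=1$. Hence $\cD_L\cP=\rho_L$. Expanding the definition of $G_L$ and
using $\partial_t^2=\sB\sB'-\Box$, one finds
\begin{equation}\label{eq:cutoff}
G-G_L=(1-\chi_L-\chi'_L)G+\chi'_L\sB'^{-1}.
\end{equation}
After subtraction of $(\eps\partial_t+1)^{-1}$, this has the form
$\sigma_1+\eps\sigma_2$, where $\sigma_1,\sigma_2$ are smooth symbols with
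all derivatives $O((1+\tau^2)^{-1})$. This proves (1).

For $a,b\geq1$ we have $\chi_a\eps\chi_b=0$, so
$\chi_a\rho_b=\chi_a\chi_b$; moreover $\chi_a\chi_b=\chi_b$ if $b\geq2a$.
This gives (2) for $a\geq2$, as well as
$\Gamma_L=\rho_1(1-\chi_L)c_L\rho_1^\top$. For $a=0$ use
$\rho_L\cC=\cD_L\cP\cC$.

Claim (3) follows by rescaling $(k,\tau)$ by $L$, since the symbol of
$\Box$ is comparable to $|k|^2+\tau^2$ on the support of $\chi_L$. For
(4), note that $\|\rho_L-\chi_L\|_1\leq C/L$ and that the kernel of
$\chi_L$ is $L^{-d-1}\check\chi((X-Y)/L)$, with $\check\chi$ in the
Schwartz class.
\end{proof}

The interaction $U$ and the operators $\cC,\cD_L,\rho_L,\chi_L$, with the
convention \eqref{eq:jump}, are invariant under time translations, under
the symmetries of $\Z^d$ which preserve $\eps$, and under the involution
$\iota(x,t)=(x_*-x,-t)$, where $x_*=(1,0,\dots,0)$.

\section{The formal expansion}\label{s:formal}

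In this section $g$ is a formal variable. An upper index $n$ denotes the
coefficient of $g^n$, and an upper index $n,m$ denotes its homogeneous
part of degree $m$.

\subsection{Effective observables}

An \emph{interaction} is an expression like a polynomial, without
constant term, whose kernels are invariant under time translations and
even lattice translations, and are rapidly decreasing away from the
diagonal. For a bounded symmetric kernel $\cK$, let $\mu_\cK$ be the
Gaussian functional in a variable $\zeta$, defined by Wick's rule with
covariance $\cK$. If $\cK$ is rapidly decreasing and $W=O(g)$ is a formal
series of interactions, we set, for a polynomial $F(\zeta,v)$,
\[
\langle F\rangle_{\cK,W}(v)=
\frac{\mu_\cK\big(F(\zeta,v)e^{-W(\zeta+v)}\big)}
{\mu_\cK\big(e^{-W(\zeta+v)}\big)} .
\]
As usual this stands for the sum over connected graphs. At each order in
$g$ it is a finite sum of absolutely convergent integrals. For a local
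polynomial $Q$ and $L\geq2$, let
\[
Q_L(v)=\langle Q(\zeta+v)\rangle_{\cC-\cD_L,U},\qquad
U_L(v)=-\log\mu_{\cC-\cD_L}\big(e^{-U(\zeta+v)}\big),
\]
where the constant term of $U_L$ is discarded. We set $Q_0=Q$ and
$U_0=U$. The degree of $Q_L^n$ is at most $\deg Q+2n$, and that of
$U_L^n$ is at most $2n+2$. The number $Q^n_L(0)$ is the sum of the
connected Dyson--Maleev graphs of order $n$ for $Q$, with infrared
cut-off.

We shall use the following classical identities, where $L\leq L'$:
\begin{gather}
\delta U_L(X)=\big(V(X)\big)_L,\qquad
Q_{L'}=\langle Q_L(\zeta+v)\rangle_{\cD_L-\cD_{L'},U_L},\label{eq:semi}\\
\big\langle\zeta\cdot\delta_\zeta F-\Delta_\cK F
+\cK\delta W(\zeta+v)\cdot\delta_\zeta F\big\rangle_{\cK,W}=0.
\label{eq:ibp}
\end{gather}
In \eqref{eq:ibp}, $\Delta_\cK$ acts on $\zeta$. Moreover, for $L\geq2$,
$W_L=U_L\circ\rho_1$ and $\hat Q_L=Q_L\circ\rho_1$ solve Polchinski's
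equations (the first one modulo constants)
\begin{align}
\partial_LW_L&=\tfrac12\Delta_{\dot c_L}W_L
-\tfrac12(\dot c_L\delta W_L)\cdot\delta W_L,\label{eq:flowW}\\
\partial_L\hat Q_L&=\tfrac12\Delta_{\dot c_L}\hat Q_L
-(\dot c_L\delta W_L)\cdot\delta\hat Q_L .\label{eq:flowQ}
\end{align}
When the interaction is restricted to a bounded region, all of these
follow from Wick's rule, in the form
$\mu_\cK(F(\zeta+v))=(e^{\Delta_\cK/2}F)(v)$. The restriction is then
removed graph by graph, by dominated convergence.

\subsection{Infrared finiteness}

The kernels of $W_L$ are continuous functions, thanks to $\rho_1$. For a
homogeneous interaction with such a kernel, let
\[
\|W\|_{L,r}=\sup_{X_1}\int|W(X_1,\dots,X_m)|
\Big(1+\frac{\diam(X_1,\dots,X_m)}L\Big)^r\dd X_2\cdots\dd X_m .
\]
We call $W$ \emph{admissible} if it is neutral, invariant under $\iota$,
and if its kernel has zero integral in each variable labelled $q$. Each
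$W^{n,m}_L$ is admissible: in any graph, an external $q$ enters through a
difference $q_x-q_y$, and $\rho_1$ preserves constants. Admissibility is
preserved by $\partial_L$ and by composition with $\chi_a$.

\begin{lem}\label{lem:gain}
If $W$ is admissible of degree $m$, if $a\geq1$ and $0<s\leq a$, then
\[
\|W\circ\chi_a\|_{a,r}\leq C(s/a)^2\|W\|_{s,r+2}.
\]
\end{lem}

\begin{proof}
Let $\varphi(X)=a^{-d-1}(1+|X|/a)^{-r-d-2}$. The kernel of $W\circ\chi_a$
is $\int W(Y_1,\dots,Y_m)\prod_i\chi_a(Y_i-X_i)\,\dd Y$.

Suppose that $m\geq4$. By neutrality we may assume that $Y_1,Y_2$ are
labelled $q$ and $Y_3$ is labelled $p$. For $i=1,2$, we can replace
$\chi_a(Y_i-X_i)$ with $\chi_a(Y_i-X_i)-\chi_a(Y_3-X_i)$ without changing
the integral. This difference is bounded by
\[
C\frac{|Y_i-Y_3|}a\big(\varphi(Y_i-X_i)+\varphi(Y_3-X_i)\big).
\]
We obtain four terms. In each of them, every $X_i$ is tied by $\varphi$
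to some $Y_{\sigma(i)}$, and there is a factor
$(\diam Y/a)^2\leq(s/a)^2(1+\diam Y/s)^2$. Also
\[
1+\frac{\diam X}a\leq\Big(1+\frac{\diam Y}s\Big)
\prod_i\Big(1+\frac{|X_i-Y_{\sigma(i)}|}a\Big).
\]
Fix any $X_i$. Integrating over the other $X$, then over the $Y$ other
than $Y_{\sigma(i)}$, then over $Y_{\sigma(i)}$, gives the claim.

Suppose that $m=2$. By translation invariance, the $(p,q)$ component of
the kernel is $\Sigma(Y_1-Y_2)+\eps_{y_1}\Sigma'(Y_1-Y_2)$. The second
term does not contribute to $W\circ\chi_a$, as $\chi_a\eps\chi_a=0$.
Admissibility shows that $\Sigma$ is even and has zero integral. So, with
$\psi=\chi_a*\chi_a$,
\[
\psi*\Sigma(X)=\frac12\int\Sigma(Y)
\big(\psi(X+Y)+\psi(X-Y)-2\psi(X)\big)\dd Y .
\]
The second difference is bounded by
$C(|Y|/a)^2(\varphi(X+Y)+\varphi(X-Y)+\varphi(X))$, and we conclude as
before.
\end{proof}

\begin{prop}\label{prop:formal}
Let $Q$ be a local polynomial. For all $n,m$ there is $C$ such that, for
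$L\geq4$,
\begin{equation}\label{eq:formal}
\|U_L^{n,m}\circ\rho_{L/2}\|_{L,0}\leq CL^{-2}(\log L)^C,\qquad
\|Q_L^n\circ\rho_{L/2}\|\leq C(\log L)^C .
\end{equation}
Moreover the limit $\langle Q\rangle^n:=\lim_{L\to\infty}Q^n_L(0)$
exists, and
\begin{equation}\label{eq:conv}
|Q_L^n(0)-\langle Q\rangle^n|\leq CL^{1-d}(\log L)^C .
\end{equation}
\end{prop}

\begin{proof}
Set $\chi_a=1$ for $0<a<1$. We claim that for all $\kappa\in(0,\frac12]$
and all $r$ there is $C$ such that, for $L\geq2$,
\begin{equation}\label{eq:ind}
\|W_L^{n,m}\circ\chi_{\kappa L}\|_{L,r}\leq CL^{-2}(\log L)^C .
\end{equation}
We use induction on $n$ and, for fixed $n$, downward induction on $m$,
starting from $W^{n,m}_L=0$ for $m>2n+2$. The right-hand side of
\eqref{eq:flowW} for $\partial_sW^{n,m}_s$ involves only $W_s^{n,m+2}$
and terms of order less than $n$, because $W_s=O(g)$.

Since $\chi_{\kappa s/2}\,\dot c_s=\dot c_s$, we obtain
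$(\partial_sW_s)\circ\chi_{\kappa s/2}$ by replacing $W_s$ with
$W_s\circ\chi_{\kappa s/2}$ in that right-hand side. In the first term,
$\dot c_s$ costs its supremum, which is $O(s^{-d})$. In the second, it
costs its weighted $L^1$ norm, which is $O(s)$. By induction,
\[
\|(\partial_sW^{n,m}_s)\circ\chi_{\kappa s/2}\|_{s,r+2}
\leq C\big(s^{-d}s^{-2}+s\cdot s^{-4}\big)(\log s)^C
\leq Cs^{-3}(\log s)^C .
\]
If $\kappa L<1$, then $L$ is bounded and \eqref{eq:ind} is clear.
Otherwise, write
\[
W^{n,m}_L\circ\chi_{\kappa L}=W^{n,m}_2\circ\chi_{\kappa L}
+\int_2^L\big((\partial_sW^{n,m}_s)\circ\chi_{\kappa s/2}\big)
\circ\chi_{\kappa L}\,\dd s .
\]
Apply Lemma \ref{lem:gain} with the scales $\kappa s\leq\kappa L$. The
norm of the left-hand side is then at most
$CL^{-2}+C\int_2^L(s/L)^2s^{-3}(\log s)^C\dd s$, which proves
\eqref{eq:ind}.

The same induction applies to \eqref{eq:flowQ}, without Lemma
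\ref{lem:gain}. Indeed, the bounds
$\|\hat Q^{n',m'}_s\circ\chi_{\kappa s/2}\|\leq C(\log s)^C$ for the
previous indices, together with \eqref{eq:ind}, give
\[
\|(\partial_s\hat Q^{n,m}_s)\circ\chi_{\kappa s/2}\|
\leq C\big(s^{-d}+s\cdot s^{-2}\big)(\log s)^C ,
\]
whose integral up to $L$ is at most $C(\log L)^C$. As
$\rho_{L/2}=\rho_1\chi_{L/2}$ for $L\geq 4$, we have proved
\eqref{eq:formal}.

For $m=0$ the second term of \eqref{eq:flowQ} is absent, since
$\delta W_s(0)=0$ by neutrality. Hence
$|\partial_sQ^n_s(0)|\leq Cs^{-d}(\log s)^C$, and \eqref{eq:conv} follows.
\end{proof}

\subsection{The first two orders}

In this subsection all the variables are taken at time $0$.

\begin{lem}\label{lem:first}
For neighbours $x,y$,
\[
\langle p_xq_x\rangle^0=\beta,\qquad
\langle(p_x-p_y)(q_x-q_y)\rangle^0=-\alpha,\qquad
\langle p_xp_y(q_x-q_y)^2\rangle^0=-\frac{\alpha^2}2 .
\]
For arbitrary sites $x,y$ one has $\langle p_xq_y\rangle^1=0$.
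\end{lem}

\begin{proof}
Integrating over $\tau$ and using \eqref{eq:jump}, we get
\[
\langle p_xq_y\rangle^0=\int e^{ik\cdot(x-y)}
\frac{1+\gamma_k}{2\sqrt{1-\gamma_k^2}}\,\frac{\dd k}{(2\pi)^d}
-\frac{\delta_{xy}}2 .
\]
Thus $\langle p_xq_x\rangle^0=\beta$, and
$\langle p_x(q_x-q_y)\rangle^0=-\alpha/2$ for neighbours. Wick's rule
gives the two other values.

Let $G^L=G-G_L$. By symmetry, the contraction of $p_x(q_x-q_y)$ with
$G^L$ has the same value $-\alpha_L/2$ on all ordered pairs of
neighbours, and $\alpha_L\to\alpha$. Contracting two legs of $U$ with
each other therefore produces $g\alpha_L\int q\,\sB'p$. Hence
$(p_xq_y)^1_L(0)$ is $-\alpha_L$ times the kernel of $G^L\sB'G^L$ at
equal times. Now
\[
G\sB'G=\big(\sB(\sB\sB'+\partial_t^2)-2\sB\sB'\eps\partial_t\big)\Box^{-2}.
\]
The symbols involved are bounded by a multiple of that of $\Box^{-1}$,
which is integrable. By \eqref{eq:cutoff} the same is true of
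$G^L\sB'G^L$, uniformly in $L$, so we can pass to the limit by dominated
convergence. At equal times the kernel of $G\sB'G$ vanishes, because for
$\lambda>0$ both $(\lambda^2-\tau^2)/(\lambda^2+\tau^2)^2$ and
$\tau/(\lambda^2+\tau^2)^2$ have zero integral in $\tau$.
\end{proof}

\section{The asymptotic expansion}\label{s:asym}

We return to $g=1/(2S)$. Both theorems will follow from the next
statement.

\begin{prop}\label{prop:main}
For every neutral local polynomial $Q$ and every $J$,
\[
\E[Q]=\sum_{n<J}g^n\langle Q\rangle^n+O(g^J),
\]
uniformly in the limit state, in the unit vector $\Psi\in\ker K$, and
over the translates of $Q$.
\end{prop}

\subsection{Splitting the field}

Fix an integer $I\geq1$, on which constants may depend. Let
\[
\Lambda=g^{-1/4}\geq2,\qquad L_0=0,\qquad L_j=4\Lambda^{j-1}\quad(1\leq j\leq I),
\]
and $\cC_j=\cD_{L_j}-\cD_{L_{j+1}}$ for $0\leq j<I$. All the $L_j$ are
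bounded by a fixed power of $S$. By Lemma \ref{lem:prop},
\begin{equation}\label{eq:Cj}
\|\cC_j\|_\infty\leq C,\qquad\|\cC_j\|_1\leq CL_{j+1}^2 .
\end{equation}
We enlarge $\E$ by variables $\xi_1,\dots,\xi_I$, independent of $u$ and
of each other, where $\xi_j$ obeys Wick's rule with covariance
$\Gamma_{L_j}$. Let $\xi_0=0$ and
\[
v_j=\rho_{L_j}u+\xi_j\qquad(0\leq j\leq I),
\]
so that $v_0=u$. By Lemma \ref{lem:prop}, every polynomial $F$ in
$v_0,\dots,v_I$ satisfies
\begin{equation}\label{eq:apriori}
|\E[F]|\lesssim\|F\| ,
\end{equation}
and under $\E$ we may replace $v_i$ with $\rho_{L_j/2}v_i$ whenever
$i\geq j$.

The purpose of the noise is that $v_j-v_{j+1}$ can be integrated by
parts without affecting the longer wavelengths.

\begin{lem}\label{lem:slice}
Let $0\leq j<I$, let $F$ be a polynomial of bounded degree in
$v_j,\dots,v_I$, and let $\delta_i$ be the derivative in $v_i$. Uniformly
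in $X$,
\[
\E\Big[\big(v_j-v_{j+1}+\cC_jV(v_0)\big)(X)\,F-\cC_j\delta_jF(X)\Big]
=O(S^{-\infty})\|F\| .
\]
\end{lem}

\begin{proof}
Apply $\cC_j$ to the identity of Proposition \ref{prop:SD}. By
\eqref{eq:Cj} the error remains $O(S^{-\infty})$. Since
$\cC_j\cP=\rho_{L_j}-\rho_{L_{j+1}}$, we get, for a monomial $F'$ in $u$,
\[
\E\Big[\big((\rho_{L_j}-\rho_{L_{j+1}})u+\cC_jV\big)(X)\,F'
-\cC_j\delta F'(X)\Big]=O(S^{-\infty}).
\]
At first this holds for almost every $X$. It holds for every $X$,
because the only discontinuous terms are $\E[u(X)F']$ and the kernel
$\cC_0(X,\cdot)$, and by \eqref{eq:jump} they are continuous from the
same side. It then extends to polynomials by integration.

We use it for $F$, averaged over the noise. Here
$\delta=\sum_{i\geq j}\rho_{L_i}^\top\delta_i$. By Lemma
\ref{lem:prop}(2), the kernel $\cC_j\rho_{L_i}^\top=(\rho_{L_i}\cC_j)^\top$
equals $\cC_j-\Gamma_{L_j}$ for $i=j$, equals $\Gamma_{L_{j+1}}$ for
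$i=j+1$, and vanishes for $i>j+1$. On the other hand, by Wick's rule,
\[
\E[(\xi_j-\xi_{j+1})(X)F]
=\E[(\Gamma_{L_j}\delta_j-\Gamma_{L_{j+1}}\delta_{j+1})F(X)].
\]
The sum of the two identities is the claim.
\end{proof}

\subsection{Induction on the scale}

\begin{prop}\label{prop:scale}
Let $0\leq j\leq I$, let $Q$ be a local polynomial and let $J\geq1$. For
every polynomial $F$ of bounded degree in $v_j,\dots,v_I$,
\begin{equation}\label{eq:Hj}
\Big|\E\Big[\Big(Q(v_0)-\sum_{n<J}g^nQ^n_{L_j}(v_j)\Big)F\Big]\Big|
\lesssim g^J\|F\| ,
\end{equation}
uniformly over the translates of $Q$.
\end{prop}

\begin{proof}
For $j=0$ the left-hand side vanishes. Assume the result for some $j<I$,
for all $Q$, all $J$ and all degrees. Write $\zeta=v_j-v_{j+1}$ and
$v=v_{j+1}$, and let
\[
\tilde U=U_{L_j}\circ\rho_{L_j/2},\qquad
\tilde Q=Q_{L_j}\circ\rho_{L_j/2},\qquad
b^n(X)=\cC_j\delta\tilde U^n(X),
\]
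all evaluated at $\zeta+v$. As $\cC_j\rho_{L_j/2}^\top=\cC_j$, we have
$b^n=(\cC_j\delta U^n_{L_j})\circ\rho_{L_j/2}$. By \eqref{eq:formal} and
\eqref{eq:Cj},
\begin{equation}\label{eq:b}
\|\tilde Q^n\|\lesssim1,\qquad
\sup_X\|b^n(X)\|\lesssim\Lambda^2=g^{-1/2} .
\end{equation}
(For $j=0$ this is immediate, since $L_1=4$.) The point is that the loss
is $\Lambda^2$, however large $L_j$ is.

\medskip\noindent\emph{Solving order by order.} On polynomials in
$(\zeta,v)$, let
\[
\cL=\zeta\cdot\delta_\zeta-\Delta_{\cC_j}
=e^{-\Delta_{\cC_j}/2}\,(\zeta\cdot\delta_\zeta)\,e^{\Delta_{\cC_j}/2},
\]
with $\Delta_{\cC_j}$ acting on $\zeta$. The operator
$\zeta\cdot\delta_\zeta$ multiplies a monomial by its degree in $\zeta$,
and $\|\cC_j\|_\infty\leq C$. So any polynomial $P(\zeta,v)$ can be
written $E(v)+\cL Z(\zeta,v)$, with $\deg Z\leq\deg P$ and
$\|Z\|\leq C\|P\|$. We define $E^n(v)$ and $Z^n(\zeta,v)$ recursively by
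\begin{equation}\label{eq:rec}
\tilde Q^n=E^n+\cL Z^n+\sum_{n'=1}^nb^{n'}\cdot\delta_\zeta Z^{n-n'} .
\end{equation}
Their degrees are bounded independently of $S$, and \eqref{eq:b} gives
$\|Z^n\|\lesssim g^{-n/2}$.

To identify $E^n$, view \eqref{eq:rec} as an identity between formal
series and apply $\langle\cdot\rangle_{\cC_j,\tilde U}$. By
\eqref{eq:ibp}, $\sum g^nE^n=\langle\tilde Q\rangle_{\cC_j,\tilde U}$. By
\eqref{eq:semi} and $\rho_{L_j/2}\cC_j\rho_{L_j/2}^\top=\cC_j$, this means
that
\[
E^n=Q^n_{L_{j+1}}\circ\rho_{L_j/2}.
\]
Under $\E$, we can thus replace $E^n(v)$ with $Q^n_{L_{j+1}}(v_{j+1})$.

\medskip\noindent\emph{The error terms.} Let $F$ be a polynomial in
$v_{j+1},\dots,v_I$ with $\|F\|=1$, and let $Z=\sum_{n<2J}g^nZ^n$, so
that $\|Z\|\lesssim1$. Apply Lemma \ref{lem:slice} to each factor $\zeta$
in each monomial of $ZF$, and sum. As $F$ does not depend on $\zeta$, we
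obtain
\[
\E\big[\big(\cL Z+\cC_jV(v_0)\cdot\delta_\zeta Z\big)F\big]=O(S^{-\infty}).
\]
We now use the induction hypothesis for the local polynomials
$g^{-1}V(Y)$, with test polynomials
$(\cC_j(\cdot,Y)\cdot\delta_\zeta Z)F$, and we integrate over $Y$. This
integration costs $\|\cC_j\|_1$, which is at most a fixed power of $S$.
Therefore, by \eqref{eq:semi}, for a large enough fixed $J'\geq2J$,
\[
\Big|\E\Big[\Big(\cL Z+\sum_{n'=1}^{J'}g^{n'}b^{n'}\cdot\delta_\zeta Z\Big)F
\Big]\Big|\lesssim g^J .
\]
Expand $Z$. Since $n'\geq1$, the term
$g^{n+n'}b^{n'}\cdot\delta_\zeta Z^n$ has norm $\lesssim g^{(n+n')/2}$.
By \eqref{eq:apriori}, the terms with $n+n'\geq2J$ contribute
$\lesssim g^J$. The other terms are summed by \eqref{eq:rec}, and we find
\[
\Big|\sum_{n<2J}g^n\,
\E\big[\big(Q^n_{L_j}(v_j)-Q^n_{L_{j+1}}(v_{j+1})\big)F\big]\Big|
\lesssim g^J .
\]
By \eqref{eq:formal} and \eqref{eq:apriori}, the terms with $n\geq J$ are
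themselves $\lesssim g^J$. Adding \eqref{eq:Hj} at level $j$, we obtain
\eqref{eq:Hj} at level $j+1$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Let $L=L_I$. Proposition \ref{prop:scale}, with $F=1$, gives
\[
\Big|\E[Q]-\sum_{n\leq J}g^n\E[Q^n_L(v_I)]\Big|\lesssim g^{J+1}.
\]
Here $Q^n_L$ may be replaced with $Q^n_L\circ\rho_{L/2}$. This polynomial
is neutral and has norm $\lesssim1$. Its degree is at most
$m=\deg Q+2J$, which does not depend on $I$.

By neutrality, each of its non-constant monomials contains a factor
$v_I(X)$ labelled $p$, that is, $\rho^+_Lp(X)+\xi_I(X)$. The noise
contributes $\lesssim L^{-1}$, by Wick's rule and Lemma
\ref{lem:prop}(3). Let $R$ be a power of $2$ with
$\sqrt L\leq R<2\sqrt L$. By Lemma \ref{lem:prop}(4), we can replace each
$p_y(t)$ in $\rho^+_Lp(X)$ with its average $\bar p_{y,R}(t)$, at a cost
$\lesssim R/L$. In the resulting ordered products, we bound the factors
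to the left of $\bar p_{y,R}$ by their norms and we apply the last
estimate of Lemma \ref{lem:words}. They contribute
$\lesssim S^mR^{-1/2}$. Together with \eqref{eq:conv}, this shows that
\[
\big|\E[Q^n_L(v_I)]-\langle Q\rangle^n\big|\lesssim S^mL^{-1/4}.
\]
It remains to choose $I$ so large that $S^mL_I^{-1/4}\leq g^{J+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Write $\cO$ in terms of the $N^\pm_x$ and $N^3_x$. In a N\'eel state,
which is invariant under rotations about the third axis, only the
monomials with as many $N^+$ as $N^-$ contribute, and $\tilde\bN=\bN$. If
$\cO$ is rotation-invariant, it contains only such monomials, and in any
limit state it is unchanged when $\bN$ is replaced with $\tilde\bN$.

In both cases, take $\Psi=\Omega$, insert \eqref{eq:DM}, and reorder the
factors by \eqref{eq:ccr}. The terms containing some $\Pi_x$ are
$O(S^{-\infty})$ by Lemma \ref{lem:words}. Hence
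\[
\omega(\cO)=\sum_iS^{r-i}\,\E[Q_{(i)}]+O(S^{-\infty}),
\]
where $i$ runs over finitely many non-negative integers and the
$Q_{(i)}$ are neutral local polynomials. We conclude by Proposition
\ref{prop:main}. The coefficients are finite combinations of the numbers
$\langle Q_{(i)}\rangle^n$, which by Proposition \ref{prop:formal} are
the limits of the cut-off sums of graphs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $\Psi=\Omega$ and two neighbours $x,y$. By \eqref{eq:bond},
\[
\frac{e(S)}d=-S^2+S\,\E[(p_x-p_y)(q_x-q_y)]
+\frac12\E[p_xp_y(q_x-q_y)^2].
\]
Proposition \ref{prop:main} gives a complete expansion. By Lemma
\ref{lem:first}, it starts with $-S^2-\alpha S-\alpha^2/4$. Similarly, in
a N\'eel state $m(S)=S-\E[p_xq_x]$, whose expansion starts with $S-\beta$
and has no term in $S^{-1}$.

Finally, let $\omega$ be any limit state. For every unit vector
$\Psi\in\ker K$, the quantity
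$\langle\Psi,\tilde N^3_x\Psi\rangle=S-\E[p_xq_x]$ has the same expansion
as in a N\'eel state, uniformly in $x$. Averaging over $x$, we get
$\langle\Psi,|\bM|\Psi\rangle=m(S)+O(S^{-\infty})$. Taking for $\Psi$ the
normalized vectors $P\Omega$, with $P$ a spectral projection of $|\bM|$,
we deduce that $\big\||\bM|-m(S)\big\|=O(S^{-\infty})$. By Proposition
\ref{prop:M}, the limit in the statement is $\||\bM|\Omega\|^2$.
\end{proof}

\begin{rem}
The factors of $Q$ in Proposition \ref{prop:main} need not have equal
times. The same proof therefore justifies spin-wave theory for
imaginary-time correlation functions, at fixed sites and at fixed times
in units of $1/S$.
\end{rem}

\appendix
\section*{Appendix: a proof for Gaussian domination}
\addcontentsline{toc}{section}{Appendix: a proof for Gaussian domination}

The following argument for Proposition \ref{prop:GD} is that of
\cite{DLS}. We include it to make clear that the staggered field does no
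harm. It relies on the trace inequality (\cite{DLS}, Lemma 4.1; see also
\cite{FILS})
\begin{multline*}
\big|\tr e^{A\otimes1+1\otimes B+\sum C_i\otimes D_i}\big|^2\\
\leq\tr e^{A\otimes1+1\otimes A+\sum C_i\otimes C_i}\;
\tr e^{B\otimes1+1\otimes B+\sum D_i\otimes D_i},
\end{multline*}
valid for real matrices $A,B,C_i,D_i$, which follows from the Trotter
formula and the Cauchy--Schwarz inequality.

By a rotation about the third axis we may assume $a\in\{1,3\}$. Let $a'$
be the other index in this set. Call $H(\varphi)$ the operator in
Proposition \ref{prop:GD}, and rotate the odd spins by $\pi$ about the
second axis. Then $H(\varphi)$ becomes the sum over the bonds of
\[
-(S^a_x-\varphi_x)(S^a_y-\varphi_y)-S^{a'}_xS^{a'}_y-(iS^2_x)(iS^2_y),
\]
plus the sum over the sites of
$d(S^a_x-\varphi_x)^2-d(S^a_x)^2-hS^3_x$. All the matrices which appear
are real.

Fix $t>0$ and let $Z(\varphi)=\tr e^{-tH(\varphi)}$. Consider a
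reflection of the torus through planes which bisect bonds. The trace
inequality gives $Z(\varphi)^2\leq Z(\varphi')Z(\varphi'')$, where
$\varphi'$ and $\varphi''$ are the symmetric functions which agree with
$\varphi$ on one half of the torus and on the other half, respectively.

The function $Z$ depends only on $\nabla\varphi$ and tends to $0$ as
$\nabla\varphi\to\infty$, so it attains its maximum. Among the
maximizers, choose $\varphi$ with the fewest bonds on which
$\varphi_x\neq\varphi_y$. If there were such a bond, reflect across it.
Both $\varphi'$ and $\varphi''$ would be maximizers, and one of them would
have fewer such bonds. Hence this maximizer is constant, and
$Z\leq Z(0)$ everywhere. Letting $t\to+\infty$ gives the proposition.

\end{document}
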